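# Finitely presented simple groups of arbitrarily large rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $k$ we construct a finitely presented simple group that cannot be generated by $k$ elements. It can be chosen to contain any given finitely generated group with solvable word problem. The groups are amalgamated products. The gluing map forces simplicity, and the action on the Bass–Serre tree forces the rank to be large.

## 1. Introduction

Write $d(G)$ for the least number of generators of $G$. Wiegold asked whether every finitely generated simple group is 2-generated (Kourovka Notebook, Problem 6.44). Guba [Gu] gave a counterexample, and Osin and Thom [OT] constructed simple groups of every finite rank. These constructions impose infinitely many relations.

For finitely presented groups the question has, to our knowledge, remained open. Finite simple groups are 2-generated. So are all finitely generated simple vigorous groups [BEH, BDHH], which include Thompson's group $V$ and the finitely generated twisted Brin–Thompson groups. The proof of the Boone–Higman conjecture in [OAI] uses twisted Brin–Thompson groups as targets, so its simple groups are 2-generated too.

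**Theorem.** *Let $k\ge 2$, and let $G_0$ be a finitely generated group with solvable word problem. There is a finitely presented simple group $\Gamma$ that contains $G_0$ and satisfies $d(\Gamma)>k$.*

The rank bound is the new assertion, already for $k=2$ and $G_0=1$. The embedding assertion alone is the theorem of [OAI], which we do not use. We do not compute $d(\Gamma)$ exactly.

**Method.** Camm [Ca] made an amalgam simple by choosing its gluing map so that every nontrivial normal subgroup meets the edge group and then contains the vertex groups. Casals-Ruiz, Garreta, Kazachkov and de la Nuez González [CGKN] showed that this can be done while the action on the Bass–Serre tree makes the group resemble a free group, in their case in its positive theory.

We follow this plan, with a lower bound on the rank as the free-group feature. The gluing maps in [Ca, CGKN] satisfy an infinite list of conditions. To obtain a finite presentation, we replace that list by a single recursion.

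Section 3 adapts the graph method of Arzhantseva and Ol'shanskii [AO], and Section 5 adapts the Rips construction [Ri]. The recursion is modelled on P. M. Neumann's self-similar groups [Ne]. Deriving infinitely many relations by conjugation follows Grigorchuk [Gr], and the last step is the commutator argument of Higman and Tits. Self-referential encoding, which we need in Sections 4–5, occurs in a different form in [OAI].

## 2. Tools

Fix $k$ and $G_0$. "Almost all" means all but finitely many. We write $X^\Omega$ for the group of functions $\Omega\to X$, $X^{(\Omega)}$ for those of finite support, and $X_\omega$ for those supported at $\omega$. Permutations act by $(a\cdot\varphi)(\omega)=\varphi(a^{-1}\omega)$.

Besides Bass–Serre theory and equivariant folds [BF], we use two published results.

**Greendlinger's lemma** [LS, V.4.4 and V.9.3]. In a $C'(\lambda)$ presentation with $\lambda\le1/6$, every nonempty reduced word representing $1$ contains a subword of a cyclic relator $r^{\pm1}$ of length greater than $(1-3\lambda)|r|$. The same holds over a free product, with normal forms and syllable length.

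**Embedding theorem** [BORS, Theorem 1.1]. Suppose the word problem of a finitely generated group is solvable in time $T(n)$, where $T^4$ is superadditive. Then the group embeds in a finitely presented group with an isoperimetric function equivalent to $n^2T(n^2)^4$.

**Feasible problems.** Let $T_0(n)$ be the total running time of a word-problem algorithm for $G_0$ on all words of length at most $n$. Put
$$f(0)=1,\qquad f(n+1)=2^{f(n)+T_0(n+1)}.$$
Then $f(n)$ is computable in time polynomial in $f(n)$. Call a problem *feasible* if it is decidable in time $f(n^c+c)$ for some integer $c\geq1$. The word problem of $G_0$ is feasible.

Since $f(n+1)\ge2^{f(n)}$, feasibility survives polynomial increases in input length and any fixed number of exponential increases in time. In particular, the embedding theorem gives:

**(2.1)** A finitely generated group with feasible word problem embeds in a finitely presented group with feasible word problem.

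**Small cancellation words.** For $t$ a power of $4$ with $t\ge4^{10}$, put
$$u_t(\alpha,\beta)=\alpha\beta^{t+1}\alpha\beta^{t+2}\cdots\alpha\beta^{2t}.$$
We use relators $\xi u_t(\alpha,\beta)$, where $\xi$ is a letter and $\alpha,\beta$ both have length $1$ or both have length $2$. Every cyclic subword of length $20t$ contains a *marker*, meaning a subword $\alpha\beta^i\alpha$ of $u_t$ with $t<i\le2t$. The relator has length greater than $t^2$. Hence:

**(2.2)** If each marker of such a relator occurs in only one position among all cyclic relators and their inverses, then its pieces are shorter than $1/1000$ of its length.

## 3. A local action that forces many generators

Let $D$ be a finitely presented group with feasible word problem. Let $n\ge100$ and $\widehat D=D*\langle x_1\rangle*\cdots*\langle x_n\rangle$. Consider finitely many relators of the form
$$h\prod_{j\ne i}x_jc_jx_j^{-1},\qquad c_j\in D,\quad h=x_i\ \text{ or }\ h\in D\setminus\{1\}.\tag{3.1}$$
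Assume that the elements $c_j^{\pm1}$, taken over all relators, are pairwise distinct and differ from all the $h^{\pm1}$. Let $D^+$ be the quotient of $\widehat D$ by these relators.

**Lemma 3.1.** *The normal form of every nontrivial element of $\ker(\widehat D\to D^+)$ contains a string of syllables $s$ such that $ss'$ is a cyclic permutation of a relator or its inverse, and $s'$ has at most $17$ syllables. Consequently $D$ is a proper subgroup of $D^+$, and both membership in $D$ and the word problem of $D^+$ are feasible.*

*Proof.* Relators have $3n-2$ syllables. Any four cyclically consecutive syllables include some $c_j^{\pm1}$, which determines the relator, orientation and position. Pieces therefore have at most five syllables. Apply Greendlinger's lemma with $\lambda=6/(3n-2)$. In particular, $D$ embeds and $x_1\notin D$.

Given a word, repeatedly replace any string consisting of all but at most $18$ syllables of a cyclic relator, or of its inverse, by the inverse of the remainder. Each step lowers syllable length and adds boundedly many letters. Let $w$ be the final normal form. If $w$ represents $d\in D$, then $w=d$ in $\widehat D$, since otherwise the first assertion applied to $wd^{-1}$ would permit another step. This gives both algorithms. ∎

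Put $\nu=5k+3$ and $n=100\nu$. Let $C$ be a finitely presented group with feasible word problem and an element of infinite order. Define $A=C^+$ using $n$ relators (3.1), with $h=x_1,\dots,x_n$. Take the $c_j$ to be distinct positive powers of that element. Then $A$ is finitely presented and **$C$ normally generates $A$**.

**Lemma 3.2.** *Let $B\le A$ be generated by $m\ge1$ conjugates $C_1,\dots,C_m$ of $C$ and $r$ further elements, with $m+r\le\nu$. Then*
$$B=D_1*\cdots*D_{m'}*B',\qquad d(B')\le r,$$
*where the $D_j$ represent the distinct $B$-conjugacy classes of the $C_i$.*

*Proof.* Conjugate so that $C_1=C$. Consider finite connected graphs $\Theta$ with first Betti number at most $r$ and marked vertices $v_1,\dots,v_m$. Edges are labelled by letters $x_j^{\pm1}$ (*$x$-edges*) or by elements of $C$. At a marked vertex, a path may insert any element of $C$ into its label.

We require two things:

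- the group $\widehat B\le\widehat C$ of labels of closed paths at $v_1$ maps onto $B$;
- for each $i$, some path from $v_1$ to $v_i$ has a label $g_i$ such that $g_iCg_i^{-1}$ maps onto $C_i$.

A wedge of $r$ loops and $m-1$ arcs satisfies these requirements. Choose $\Theta$ with the fewest $x$-edges.

A *cluster* is a component left after deleting the $x$-edges. Its valence is the number of ends of $x$-edges at it. It is *plain* if it is a tree with no marked vertex. The following moves preserve connectedness, the Betti number and both requirements.

- *Pruning:* delete a plain cluster of valence one together with its $x$-edge.
- *Exchange:* given a path crossing an $x$-edge exactly once, attach a new arc with the same endpoints and the same value in $A$, and delete that edge.

By minimality, no pruning is possible. Call a cluster *special* unless it is plain of valence two. Let $b$ be the Betti number after collapsing all clusters. There are at most $m+r-b$ non-plain clusters, and the sum of $\mathrm{val}-2$ over special clusters is $2b-2$. Plain special clusters satisfy $\mathrm{val}\le3(\mathrm{val}-2)$, and all clusters satisfy $\mathrm{val}\le3(\mathrm{val}-2)+6$. Thus fewer than $6\nu$ $x$-edges meet special clusters.

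We claim that $\widehat B\to B$ is injective. Otherwise, choose a closed path $\gamma$ at $v_1$ whose label is a nontrivial kernel element, with the fewest crossings of $x$-edges.

No two successive $x$-letters of $\gamma$ cancel across a subpath with trivial label. If they came from an edge and its reverse, we could shorten $\gamma$. If they came from different edges, exchange with an edge labelled $1$ would remove an $x$-edge from $\Theta$.

Lemma 3.1 therefore gives a subpath $\gamma'$ reading $s$, with one crossing for each $x$-syllable of $s$. It contains at least $n-8$ complete blocks $x_jc_j^{\pm1}x_j^{-1}$, and different blocks use different letters $x_j$. Discard each block whose letter labels an edge meeting a special cluster. At least $94\nu-8$ blocks remain, in at most $6\nu+2$ consecutive runs. Some run contains nine blocks.

Each of the $18$ corresponding edges is crossed only once by $\gamma'$. Indeed, its letter occurs in only one block. The two crossings in that block use different edges, because a closed path in a plain cluster has trivial label.

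The $17$ clusters between these edges are plain of valence two. None contains an endpoint of $\gamma'$, as that would force an additional crossing. Exchange $\gamma'$ with an arc reading $(s')^{-1}$, deleting the first of the $18$ edges, and prune the other $17$. We have removed $18$ $x$-edges and added at most $17$. This contradiction proves the claim.

The Kurosh theorem for $\widehat B$, which contains every $g_iCg_i^{-1}$, now gives the decomposition. Finally, $B'\cong B/\langle\!\langle C_1,\dots,C_m\rangle\!\rangle$ is $r$-generated. ∎

Put $\Omega=A/C$, with base point $o=C$.

**Corollary 3.3.** *Every nontrivial element of $A$ fixes at most one point of $\Omega$, and $\Omega$ is infinite. No subgroup $B$ as in Lemma 3.2 equals $A$.*

*Proof.* For $g\notin C$, the group $C$ is a free factor of $\langle C,g\rangle$, so $C\cap gCg^{-1}=1$. Thus the infinite group $C$ acts freely on the nonempty set $\Omega\setminus\{o\}$. If $B=A$, then $C$ is a proper free factor of $A$, although it normally generates $A$. ∎

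**Proposition 3.4.** *Let $\Gamma$ act on a tree $T$, preserving its bipartition and fixing no vertex. Suppose that the stabilizer of each vertex $v$ induces, on the edges at $v$, a permutation group $A_v$ isomorphic to $(A,\Omega)$. Then $d(\Gamma)>k$.*

*Proof.* Suppose a free group $F$ of rank $k$ maps onto $\Gamma$. Fix a vertex $v_0$ of $T$.

A *model* is an $F$-tree $Y$ with finite quotient, a base vertex $y_0$, and an equivariant map $\pi:Y\to T$ taking edges to edges and $y_0$ to $v_0$. We require every vertex outside $Fy_0$ to have two incident edges with different images.

For an edge $\varepsilon$ at $y$, let $C(\varepsilon)\le A_{\pi(y)}$ be the stabilizer of $\pi(\varepsilon)$. Let $w(y)$ be the least $r$ for which there is a subgroup $B\le A_{\pi(y)}$ such that:

- $B$ contains the image of the stabilizer $F_y$ and all the $C(\varepsilon)$;
- $B$ is generated by $r$ elements and one representative of each $B$-conjugacy class of the subgroups $C(\varepsilon)$.

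The number of representatives is at most the valence of $y$ in $F\backslash Y$. By Lemma 3.2, repeated classes can be eliminated without increasing $r$, provided that at most $\nu$ elements and subgroups are used in total. Define
$$c(Y)=b_1(F\backslash Y)+\sum_{y\in V(F\backslash Y)}w(y).$$

*There is a model with $c(Y)\le k$.* Suppose $b$ of the free generators move $v_0$. Represent $F$ by a rose with these $b$ petals, trivial edge groups, and vertex group generated by the other $k-b$ generators. Subdivide the petals and map their lifts to geodesics. The base vertex has weight at most $k-b$, and the other vertices have weight zero.

*If $c(Y)\le k$, all valences in $F\backslash Y$ are at most $2k+1$.* A non-base vertex of valence one has positive weight, since one conjugate of $C$ cannot contain two distinct point stabilizers. So the number $\ell$ of valence-one vertices is at most $1+k-b_1$. Every valence in a finite connected graph is at most $2b_1+\ell$.

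*If $c(Y)\le k$, a fold does not increase $c(Y)$.* Equivariantly fold distinct edges $\varepsilon_i=[y,y_i]$, $i=1,2$, with the same image. The result is a model. By the bipartition, $y$ is not in the orbit of either $y_i$. Only the weight at the common image $y'$ of $y_1,y_2$ can change. Let $B_i$ realize $w(y_i)$.

1. If $y_1,y_2$ lie in different orbits, then $b_1$ is unchanged and $F_{y'}=\langle F_{y_1},F_{y_2}\rangle$. The subgroup $\langle B_1,B_2\rangle$ gives $w(y')\le w(y_1)+w(y_2)$.
2. If $y_2=gy_1$ but the edges lie in different orbits, then $b_1$ drops by one and $F_{y'}=\langle F_{y_1},g\rangle$. Adjoining the image of $g$ to $B_1$ gives $w(y')\le w(y_1)+1$.
3. If $\varepsilon_2=g\varepsilon_1$, then $b_1$ is unchanged and $F_{y'}=\langle F_{y_1},g\rangle$. The image of $g$ already lies in $C(\varepsilon_1)\le B_1$, so $w(y')\le w(y_1)$.

Each case uses at most $4k+2$ subgroups and $k+1$ elements, so Lemma 3.2 applies.

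Choose finitely many $g_j\in F$ that fix $v_0$ and whose images generate $A_{v_0}$. If $g_jy_0\ne y_0$, then two consecutive edges of $[y_0,g_jy_0]$ have the same image. Folding them lowers $\sum_j\operatorname{dist}(y_0,g_jy_0)$. After finitely many folds, every $g_j$ fixes $y_0$. Then $A$ is generated by at most $2k+1$ conjugates of $C$ and $k$ elements, contradicting Corollary 3.3. ∎

## 4. Choosing the point stabilizer

We will need $C$ to contain a group defined in terms of $A/C$. To avoid circularity, we first construct one group containing every possible candidate.

Let $K_i=\langle\kappa_i\rangle$ be cyclic of order $2000$, for $i=1,2$, and put $J=K_1*K_2$. Consider presentations whose generators are $\kappa_1,\kappa_2$ and a set of nonempty strings over a finite set of positive integers. The *level* of a string is its length, and the $\kappa_i$ have level zero. The relators are $\kappa_1^{2000},\kappa_2^{2000}$ and a set $\mathcal R$ of cyclically reduced words.

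Call such a presentation *admissible* if:

- **(A1)** Each word in $\mathcal R$ has length at least $2000$ and contains at most one $\kappa$-letter. The levels of its letters differ by at most $4$.
- **(A2)** The presentation satisfies $C'(1/1000)$.
- **(A3)** The words in $\mathcal R$ have bounded length, and membership in $\mathcal R$ is feasible.
- **(A4)** The letters of level at most $1$ generate the group.

**Proposition 4.1.** *There is a finitely presented group $U$ with feasible word problem, containing $G_0$ and $J$, such that $J$ normally generates $U$ and every group with an admissible presentation embeds in $U$ by a map fixing $\kappa_1,\kappa_2$.*

*Proof.* List Turing machines $\mathcal M_e$ so that each occurs infinitely often and $\mathcal M_e$ is computable in time polynomial in $e$.

Consider the cyclically reduced words of length at most $e$ in the $\kappa_i$ and the strings over $\{1,\dots,e\}$ of level at most $m$. Let $\mathcal R_e(m)$ consist of those that satisfy (A1) and are accepted by $\mathcal M_e$ within $f(\ell^e+e)$ steps, where $\ell$ is the input length. Let $\mathcal R_e$ be the union of those $\mathcal R_e(m)$ for which (A2) holds. The set $\mathcal R$ of any admissible presentation equals some $\mathcal R_e$.

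Make the alphabets for different $e$ disjoint, apart from the $\kappa_i$, and take the union of the presentations. Add generators $\mu_1,\mu_2$ of level zero. For the $j$th level-one letter $\xi$ of the $e$th alphabet, add the *linking relator*
$$\xi\,u_t(\mu_1,\mu_2),\qquad t=4^{2^{e+4}+j}.$$
By (A1), (A2) and (2.2), the resulting presentation satisfies $C'(1/1000)$. Let $H$ be the subgroup generated by $\kappa_1,\kappa_2,\mu_1,\mu_2$.

If a word in the $e$th alphabet contains more than half a relator, that relator belongs to the $e$th presentation. Greendlinger's lemma therefore shows that every admissible group embeds, and by (A4) its image lies in $H$. The same argument embeds $J$.

We check that $H$ has feasible word problem. Given a word of length $n$ in its four generators, repeatedly reduce freely and replace more than $0.997$ of a relator by the inverse of the remainder. Give a letter of level $j$ weight $2^j$. Weights within a relator differ by a factor at most $16$, and $16\cdot0.003<0.997$. Each replacement therefore lowers total weight. There are at most $n$ steps, all words have length at most $n$, and all their letters have level at most $\log_2n$.

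A letter specific to the $e$th alphabet can first appear only through one of its linking relators. This requires $e\le\log_2\log_2n$. So it suffices to compute $\mathcal R_e(m)$ for these $e$ and for $m\le\log_2n+4$. The machine inputs have length $\ell=O(e^2(m+1))$, whence
$$\ell^e+e\le2^{O((\log\log n)^2)}\le n$$
for large $n$. Exhaustive search is therefore feasible.

By (2.1), embed $H\times G_0$ in a finitely presented group $D$ with feasible word problem. Form $U=D^+$ as in Lemma 3.1 with $100$ new letters. Let $h$ run through these letters and a finite set of nontrivial generators of $D$, and take the $c_j$ to be distinct large powers of $\kappa_1\kappa_2$. Killing $J$ kills every generator of $U$. ∎

From now on, **$C=U*U'$**, where $U'$ is a copy of $U$, and $A,\Omega,o$ are as in Section 3.

## 5. A substitute for the wreath product

Choose a finite symmetric generating set $\mathbb A$ of $A$ containing $K_1\cup K_2$. Introduce letters $y_\omega,z_\omega,p_\omega,q_\omega$ for $\omega\in\Omega$. Here $p_{h\omega}$ and $p_\omega$ are the same letter for $h\in K_1$, and $q_{h\omega}$ and $q_\omega$ are the same letter for $h\in K_2$.

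Let $W$ be generated by these letters and $\kappa_1,\kappa_2$. Its relators are $\kappa_i^{2000}$ and the following words, where $\xi\in\{y,z\}$ and $a\in\mathbb A$:
$$\xi_{a\omega}u(y_\omega,z_\omega),\qquad p_\omega u(y_\omega,z_\omega),\qquad q_\omega u(y_\omega,z_\omega)\qquad(\omega\in\Omega),\tag{W1}$$
$$\xi_\omega u(p_\omega p_{\kappa_2\omega}^{-1},\,p_\omega p_{\kappa_2^2\omega}^{-1}),\qquad \xi_\omega u(q_\omega q_{\kappa_1\omega}^{-1},\,q_\omega q_{\kappa_1^2\omega}^{-1})\qquad(\omega\ne o),\tag{W2}$$
$$\kappa_i\,u(y_o,z_o)\qquad(i=1,2).\tag{W3}$$
Each of these finitely many patterns uses its own word $u=u_t$, with $t$ independent of $\omega$. Note that (W2) is not imposed at $o$.

**Lemma 5.1.** *This presentation is admissible.*

*Proof.* Name a letter by its symbol, followed by the shortlex-least word in $\mathbb A$ carrying $o$ to one of its subscripts. In a relator at $\omega$, every level is within $2$ of the level of $y_\omega$. This gives (A1). Membership in $C$ is feasible, which gives (A3). By (W1) and (W3), $y_o,z_o$ generate $W$, which gives (A4).

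For (A2) we use (2.2). A marker from (W1) or (W3) can occur only in a positive relator of one of those types. In such a relator with parameter $t$, a run of one $z$-letter has length $1$ or a length in $(t,2t+1]$. These intervals are disjoint for different $t$. Thus the marker determines the pattern, $\omega$ and the position.

Now consider a $p$-relator in (W2); the $q$-case is symmetric. Its three $p$-letters are distinct, since $J\le C$ acts freely on $\Omega\setminus\{o\}$. In a marker, all positive letters coincide and the negative ones do not, which determines the orientation. If a marker at $\omega$ also occurs at $\omega'$, then
$$K_1\omega'=K_1\omega,\qquad K_1\kappa_2^2\omega'=K_1\kappa_2^2\omega.$$
Hence $\omega'=h\omega$ with $h\in K_1$ and $\kappa_2^2h\kappa_2^{-2}\in K_1$. In $J=K_1*K_2$ this forces $h=1$. The exponent in the marker then determines the pattern and position. ∎

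By Proposition 4.1, we may now regard **$J\le W\le U\le C$**.

For $\xi\in\{y,z,p,q\}$ and $a\in A$, define $\xi[a]\in W^\Omega$ by $\xi[a](\omega)=\xi_{a\omega}$. Then $b\cdot\xi[a]=\xi[ab^{-1}]$. Let $M_0$ be the group generated by these functions. By (W1), it is generated by $y[1],z[1]$.

Let $S_0$ be the group with generators $\xi_a$ for $a\in A$, with the same identifications of letters as above, and relators (W1) and (W2) at every $a\in A$. The group $A$ acts on it by $b\cdot\xi_a=\xi_{ab^{-1}}$.

Substituting $\xi[a]$ for $\xi_a$ turns a word $g$ into a function $\hat g\in M_0$. A relator (W1) gives the trivial function. A relator (W2) at $a$ gives a function supported at $a^{-1}o$, with value $y_o$ or $z_o$. Consequently $W^{(\Omega)}\le M_0$, and there is a surjection $S_0\to M_0/W^{(\Omega)}$. Distinct letters of $S_0$ represent distinct nontrivial elements, as one sees by evaluating at almost any $\omega$ and applying Greendlinger's lemma.

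Write $M_0=W_o\times M_0'$, where $M_0'$ consists of the functions trivial at $o$. Let $p',q'$ be the projections of $p[1],q[1]$ to $M_0'$. The projections of $y[1],z[1]$ generate $M_0'$, so (W2) gives
$$M_0'=\langle p'(h\cdot p')^{-1}:h\in K_2\rangle=\langle q'(h\cdot q')^{-1}:h\in K_1\rangle.\tag{5.1}$$
Also, $K_2$ fixes $q'$.

**Lemma 5.2.** *If $g\ne1$ in $S_0$, then $\hat g$ takes each value only finitely often.*

*Proof.* Changing the word for an element changes its function at finitely many points. So assume that $g$ is a shortest word, and let $h$ be a shortest word for a given element of $W$. Let $Z$ be the finite set of letters in those relators of $S_0$ that share a letter with $g$.

By Corollary 3.3, for almost all $\omega$ the substitution $\xi_a\mapsto\xi_{a\omega}$ is injective on $Z$. For almost all $\omega$, the resulting levels also exceed $5$ and exceed every level in $h$ by more than $4$. Fix such an $\omega$, and let $g_\omega$ be the substituted word.

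If $g_\omega=h$ in $W$, then $g_\omega h^{-1}$ contains more than half of a relator $\rho$. By the gap in levels and the minimality of $h$, this subword lies in $g_\omega$. So $\rho$ has type (W1) or (W2), at some point $\omega'$.

A letter shared by $\rho$ and $g_\omega$ gives $b\omega'=ca\omega$. Here $\xi_a$ occurs in $g$, the element $b$ comes from the pattern of $\rho$, and $c$ lies in $1$, $K_1$ or $K_2$ according to $\xi$. The relator of $S_0$ with the same pattern at $b^{-1}ca$ contains $\xi_a$ and becomes $\rho$ under the substitution. By injectivity on $Z$, the word $g$ contains more than half of that relator. This contradicts minimality. ∎

We next choose embeddings $\iota_1,\dots,\iota_{2s}:W\to C$ such that:

- their images lie in pairwise distinct conjugates of the factors $U,U'$;
- the images of $\iota_1,\dots,\iota_s$ generate $C$;
- $\iota_{s+l}(w)=c_lwc_l^{-1}$ for some $c_l\in C$, for $1\le l\le s$.

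To do so, note that finitely many conjugates $h_jWh_j^{-1}$ with $h_j\in U$ generate $U$. Choose distinct nontrivial $w_j\in W$, and use primes for copies in $U'$. For the first $s$ embeddings, take $W$, $W'$, the conjugates of $W$ by $w_j'h_j$, and the conjugates of $W'$ by $w_jh_j'$. Then choose the $c_l$ to give unused conjugates of $U$.

A *coefficient group* is a group $X$ with homomorphisms $\theta_1,\dots,\theta_{2s}:W\to X$ whose images generate $X$, and a homomorphism $\tau:X\to C$ with $\tau\theta_i=\iota_i$. Define
$$M(X)=\langle\theta_i\circ M_0:1\le i\le2s\rangle\le X^\Omega,\qquad P(X)=M(X)\rtimes A.$$
The group $M(X)$ is finitely generated and contains $X^{(\Omega)}$. Let $S$ be the free product of $2s$ copies of $S_0$.

**Lemma 5.3.** *The natural map $S\to M(X)/X^{(\Omega)}$ is an isomorphism. If $\varphi\in M(X)$ and $\tau\circ\varphi=1$, then $\varphi$ has finite support.*

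*Proof.* Both statements follow once we show that the composite $S\to C^\Omega/C^{(\Omega)}$ is injective.

In the Bass–Serre tree of $U*U'$, the groups $\iota_i(W)$ fix distinct vertices $v_i$. Let $Z$ be the finite subtree they span. Let $T_i$ be the set of vertices outside $Z$ whose nearest point in $Z$ is $v_i$.

Edge stabilizers are trivial. Thus, for almost all $w\in W$, the element $\iota_i(w)$ moves every edge of $Z$ at $v_i$ out of $Z$. It then maps $T_j\cup\{v_j\}$ into $T_i$ for all $j\ne i$.

Given a nontrivial normal form in $S$, Lemma 5.2 shows that all its syllables evaluate to such elements at almost every $\omega$. By ping-pong, their product is nontrivial there. ∎

**Lemma 5.4.** *A presentation of $P(X)$ is obtained from a presentation of $X=X_o$ by adding finitely many generators and relations.*

*Proof.* Add a finite presentation of $A$ and symbols $\xi^{(i)}$, for $\xi\in\{y,z,p,q\}$ and $1\le i\le2s$. The word $a^{-1}\xi^{(i)}a$ is to represent $\theta_i\circ\xi[a]$. Impose the following relations.

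1. $K_1$ commutes with each $p^{(i)}$, and $K_2$ commutes with each $q^{(i)}$.
2. For each $i$, each pattern (W1), (W2) at $1\in A$ equals the element of $X_o$ that it represents.
3. $C$ commutes with $X$.
4. $\xi^{(i)}$ acts on $X$ by conjugation in the same way as $\theta_i(\xi_o)$.

Finitely many relations suffice because $C$ and $X$ are finitely generated. The resulting group $\widehat P$ maps onto $P(X)$.

Let $\widehat M$ be the subgroup generated by the symbols $\xi^{(i)}$. By (2), it is normalized by $A$ and contains $X$. By (4), each element of $\widehat M$ acts on $X$ as conjugation by the value at $o$ of the function it represents.

For $a\notin C$, the subgroup $aXa^{-1}\le\widehat M$ represents functions trivial at $o$. It therefore commutes with $X$. By (3), it depends only on $ao$. So these subgroups, indexed by $\Omega$, commute pairwise. They are permuted by $A$ and normalized by $\widehat M$. Hence the normal closure of $X$ in $\widehat P$ maps isomorphically onto $X^{(\Omega)}$.

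Killing $X$ leaves a presentation of $S\rtimes A$, which is $P(X)/X^{(\Omega)}$ by Lemma 5.3. Thus $\widehat P\cong P(X)$. ∎

## 6. The recursion

For a coefficient group $X$, put
$$M'(X)=\{\varphi\in M(X):\varphi(o)=1\},\qquad L(X)=M'(X)\rtimes C.$$
Then $M(X)\rtimes C=X_o\times L(X)$, and $M'(X)$ is generated by the groups $\theta_i\circ M_0'$. We construct a coefficient group $R$ with $R\cong L(R)$.

Start with
$$\widetilde R=C*W^{(1)}*\cdots*W^{(s)},$$
where the $W^{(l)}$ are copies of $W$. Make it a coefficient group by setting
$$\theta_l=\iota_l,\qquad\theta_{s+l}(w)=c_lw^{(l)}c_l^{-1},\qquad\tau|_C=\mathrm{id},\qquad\tau(w^{(l)})=w.$$
In $M'(\widetilde R)$, put
$$\mathbf p_l=\theta_l\circ p',\qquad\mathbf q_l=\theta_{s+l}\circ q',\qquad g_l=\mathbf p_l\mathbf q_l.$$
Define $\psi:\widetilde R\to L(\widetilde R)$ by
$$\psi(c)=c,\qquad\psi(w^{(l)})=g_lwg_l^{-1}.\tag{6.1}$$
On the right, $c$ and $w$ belong to the acting group $C$. The composite of $\psi$ with the projection to $C$ is $\tau$.

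**Lemma 6.1.** *The map $\psi$ is surjective.*

*Proof.* Its image contains $C$. Since $K_1,K_2\le W$, it also contains
$$g_l(h\cdot g_l)^{-1}=\mathbf p_l\,\mathbf q_l(h\cdot\mathbf q_l)^{-1}(h\cdot\mathbf p_l)^{-1}\qquad(h\in K_1\cup K_2).$$
For $h\in K_2$, these elements are $\mathbf p_l(h\cdot\mathbf p_l)^{-1}$, and by (5.1) they generate $\theta_l\circ M_0'$. We can therefore remove the outer factors for $h\in K_1$. By (5.1) again, the image contains $\theta_{s+l}\circ M_0'$. ∎

Define increasing normal subgroups of $\widetilde R$ by
$$N_0=1,\qquad N_{j+1}=\psi^{-1}\big(N_j^{(\Omega\setminus\{o\})}\big),\qquad N=\bigcup_jN_j.$$
They lie in $\ker\tau$, so $R=\widetilde R/N$ is a coefficient group. By Lemma 5.3,
$$\ker\big(P(\widetilde R)\to P(R)\big)=N^{(\Omega)}.\tag{6.2}$$
Since $\psi^{-1}(N^{(\Omega\setminus\{o\})})=N$, we obtain an **isomorphism $\psi:R\to L(R)$**.

**Lemma 6.2.** *Let $Q\le R$. Suppose every element of $\psi(Q)$ belongs to $M'(R)$ and takes all its values in $Q$. Then $Q=1$.*

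*Proof.* The first hypothesis gives $\tau(Q)=1$. By Lemma 5.3, every element of $\psi(Q)$ then has finite support.

Define the length of $r\in R$ to be the least $m$ in an expression
$$r=d_0w_1^{(l_1)}d_1\cdots w_m^{(l_m)}d_m,\qquad d_j\in C.$$
Suppose $1\ne r\in Q$ has least length. Then $m\ge1$, because $\tau$ is injective on $C$. Put $a_j=d_0w_1d_1\cdots w_{j-1}d_{j-1}$ and $b_j=a_jw_j$, computed in $C$. Formula (6.1) gives
$$\psi(r)=\prod_{j=1}^m(a_j\cdot\mathbf p_{l_j})\Big[(a_j\cdot\mathbf q_{l_j})(b_j\cdot\mathbf q_{l_j})^{-1}\Big](b_j\cdot\mathbf p_{l_j})^{-1}.$$
The $\mathbf p$-factors take values in $C$. The $j$th bracket takes values in $\theta_{s+l_j}(W)$, whose elements have length at most one.

This product is trivial in the free product $S$. There the $\mathbf p$-factors represent single letters, or their inverses, in the first $s$ free factors. The brackets lie in the last $s$ free factors. So either some bracket is trivial in $S$, or some adjacent pair of $\mathbf p$-factors cancels in $S$, in which case $l_j=l_{j+1}$.

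Distinct letters of $S_0$ are distinct elements, and $a\cdot p'$ and $a\cdot q'$ are the projections of $p[a^{-1}]$ and $q[a^{-1}]$ for $a\in C$. Hence the cancellation holds exactly as an identity of functions. Either a bracket disappears or two brackets merge.

Every value of $\psi(r)$ therefore has length less than $m$. These values lie in $Q$, so they are trivial. Thus $\psi(r)=1$, a contradiction. ∎

## 7. Proof of the theorem

Write $P=P(R)$, $L=L(R)$ and $E=M(R)\rtimes C=R_o\times L$. Let $\sigma$ interchange the two factors of $E$ by means of $\psi$, and put
$$G=P*_E(E\rtimes\langle\sigma\rangle)=\langle P,\sigma\mid\sigma^2=1,\ \sigma r\sigma=\psi(r)\ (r\in R_o)\rangle.$$
Our group is the index-two subgroup
$$\Gamma=P*_E\sigma P\sigma.$$
It contains $G_0\le U\le A$. Let $T$ be its Bass–Serre tree, and let $v$ be the vertex fixed by $P$. The group $G$ acts transitively on the oriented edges of $T$. The oriented edge $(v,\sigma v)$ has stabilizer $E$.

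### Rank

The action of $P$ on $P/E$ factors through the action of $A$ on $A/C$. The same holds at every vertex by conjugation in $G$. Proposition 3.4 gives $d(\Gamma)>k$.

### Finite presentation

Let
$$\widetilde G=\langle P(\widetilde R),\sigma\mid\sigma^2=1,\ \sigma r\sigma=\psi(r)\ (r\in\widetilde R_o)\rangle.$$
The last relations need only be imposed on finite generating sets of the factors $C$ and $W^{(l)}$. Write their right sides as in (6.1), using a fixed word for each $g_l$. By Lemma 5.4, this presentation is finite apart from the defining relations of those factors.

These defining relations are redundant. Conjugation by $\sigma$ sends a relation of the factor $C$ to a relation of $A$. It sends a relation of $W^{(l)}$ to the conjugate by $g_l$ of a relation of $A$, because $W\le A$. Thus $\widetilde G$ is finitely presented.

Suppose that the copy of $N_j$ at $o$ is trivial in $\widetilde G$. Conjugation by $A$ shows that $N_j^{(\Omega)}$ is trivial too. For $r\in N_{j+1}$ we then have $\sigma r\sigma=\psi(r)=1$. By induction, $N^{(\Omega)}$ is trivial in $\widetilde G$. Equation (6.2) now gives $\widetilde G\cong G$. Hence $G$ and its index-two subgroup $\Gamma$ are finitely presented.

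### Faithfulness

Let $Z\le E$ be the kernel of the action of $\Gamma$ on $T$. It is normal in $G$. It lies in $M(R)$ because $A$ acts faithfully on $\Omega$.

Let $Q$ be the projection of $Z$ to $R_o$. By $A$-invariance, all values of all elements of $Z$ lie in $Q$. By $\sigma$-invariance, the projection of $Z$ to $L$ is $\psi(Q)$. Lemma 6.2 gives $Q=1$, and hence $Z=1$.

### Simplicity

The finitely generated group $M(R)$ maps onto every finite direct power of $R$. So all powers of the abelianization of $R$ have a bounded number of generators, and $R$ is perfect.

For an oriented edge $\varepsilon=g(v,\sigma v)$, put $R(\varepsilon)=gR_og^{-1}\le\Gamma$. This is well defined and fixes $\varepsilon$. We have $R((\sigma v,v))=L$, and $L$ contains $R_\omega$ for every $\omega\ne o$. Thus the groups $R(\varepsilon)$ decrease along every path without backtracking. It follows that $R(\varepsilon)$ fixes the half-tree behind $\varepsilon$ pointwise.

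Let $\Delta\trianglelefteq\Gamma$ and $1\ne h\in\Delta$. By faithfulness, $h$ moves some vertex $x$. Valences are infinite, so there is an edge $\varepsilon$ leaving $x$ such that $\varepsilon$ does not point towards $hx$ and $h\varepsilon$ does not point towards $x$. The half-trees in front of $\varepsilon$ and $h\varepsilon$ are disjoint. Therefore $R(\varepsilon)$ commutes with $hR(\varepsilon)h^{-1}$. With $[a,b]=aba^{-1}b^{-1}$, we obtain
$$[r,r']=[[r,h],r']\in\Delta\qquad(r,r'\in R(\varepsilon)).$$
Since $R$ is perfect, $R(\varepsilon)\le\Delta$. Conjugating in $\Gamma$, we find that $\Delta$ contains $R_o$ or $L$.

The group $L$ contains an $A$-conjugate of $R_o$, so $L\le\Delta$ implies $R_o\le\Delta$. Applying this to $\sigma\Delta\sigma$ gives the converse. Thus $E\le\Delta$.

Since $C$ normally generates $A$, the group $E$ normally generates $P$. By symmetry it normally generates $\sigma P\sigma$. Hence $\Delta=\Gamma$, and $\Gamma$ is simple. ∎
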